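# Density of hyperbolicity for unimodal maps with non-integer or asymmetric critical order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $C^3$ unimodal maps whose critical point has the form $|x|^\ell$, where $\ell>1$ is any real number. We show that every such map becomes hyperbolic after composition with a diffeomorphism arbitrarily $C^\infty$ close to the identity. Nothing is assumed about the Schwarzian derivative or the combinatorics. The same holds for maps with negative Schwarzian derivative and different critical orders $\alpha,\beta$ on the two sides, provided both exceed a universal constant. For these orders we also prove monotonicity of bifurcations in the asymmetric family of Kozlovski and van Strien. The proofs use no complex analysis.

## 1. Introduction

Density of hyperbolicity is one of the main theorems of one-dimensional dynamics. In high smoothness its published proofs pass through the complex plane, and so they need the critical point to be that of a holomorphic map. Kozlovski and van Strien [KvS] began the study of maps which behave like $-|x|^\alpha$ to the left of the critical point and like $-|x|^\beta$ to the right, and asked how much of the classical theory survives. For density of hyperbolicity this question is already difficult when $\alpha=\beta$ is not an even integer.

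In this paper we answer it for symmetric critical points of every order, and for asymmetric critical points of large orders.

### Informal summary of the results

- Hyperbolic maps are dense, in every smooth topology, among unimodal maps with a symmetric critical point of prescribed real order $\ell>1$ (Theorem 1). For $\ell=2$ this gives a real proof of Kozlovski's $C^k$ density theorem.
- The same is true for asymmetric maps with negative Schwarzian derivative when $\alpha$ and $\beta$ are large. For these orders the bifurcations in the model family of [KvS] are monotone (Theorem 2).
- Both results follow from a lower bound for transversality sums (Theorem 3). This bound rests on a real bound with a precise constant, which says roughly that at small scales the first return maps to the critical value have convex branches.

### History of the problem

Density of hyperbolicity was proved by Jakobson [J] in the $C^1$ topology, and by Shen [Sh], after work of Blokh and Misiurewicz [BM], in the $C^2$ topology. For the quadratic family it is due to Graczyk and Świątek [GS] and to Lyubich [Ly]. Kozlovski [K2] proved it for $C^k$ unimodal maps, and Kozlovski, Shen and van Strien [KSS] for multimodal maps. These last two proofs begin with an analytic approximation, which destroys a turning point whose order is not an even integer.

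Monotonicity in the quadratic family goes back to Milnor and Thurston [MT], Douady and Hubbard, and Sullivan. Tsujii [Ts] derived it from the positivity of a transversality sum. Levin, Shen and van Strien [LSS, Theorem A.1] proved this positivity in an asymmetric power family when the orders are large in terms of the number of visits of the critical orbit to the orientation reversing branch. Our threshold does not depend on the orbit. Monotonicity for the symmetric family $a-|x|^\ell$ is announced in [BR]; we do not use that paper.

Several ideas below are borrowed. A cone of positive monotone vector fields was used for period doubling by Eckmann and Epstein [EE], and Theorem 3 is dual to such a cone condition. The use of symmetric intervals and closest returns goes back to Guckenheimer [Gu], and nice intervals to Martens [Ma].

### Open questions

**Small asymmetric orders.** We have not computed the threshold for $\alpha$ and $\beta$. Our argument does not cover orders below it, and in particular not the case $\alpha=1$ studied in [KvS].

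**Several critical points.** We do not know whether the real bound of Section 5 has a multimodal analogue.

## 2. The setting of this paper

A *unimodal map* is a continuous map $f:[-1,1]\to[-1,1)$ with $f(\pm1)=-1$ which is $C^3$, with non-zero derivative, away from the turning point $0$. We consider two classes.

1. $f\in\mathcal A_\ell$, where $\ell>1$, if $f=\phi(|\psi|^\ell)$ near $0$.
2. $f\in\mathcal S_{\alpha,\beta}$, where $\alpha,\beta\ge3$, if the Schwarzian derivative $Sf$ is negative and, near $0$,
$$f(x)=f(0)-|\psi_-(x)|^\alpha\quad(x\le0),\qquad f(x)=f(0)-|\psi_+(x)|^\beta\quad(x\ge0).$$

Here $\phi,\psi,\psi_\pm$ are local $C^3$ diffeomorphisms and $\psi(0)=\psi_\pm(0)=0$. If $f$ lies in one of these classes and $h$ is a diffeomorphism of $[-1,1]$ sufficiently $C^\infty$ close to the identity, then $h\circ f$ lies in the same class.

The map $f$ is *hyperbolic* if all its periodic orbits are hyperbolic and $0$ lies in the basin of an attracting one.

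**Some notation.** We write $N_g=g''/g'$. The letters $c,C$ denote positive constants which may change from line to line. The *height* of a point $x$ is $f(0)-f(x)$.

## 3. Statement of results

**Density of hyperbolicity.**

**Theorem 1.** *There is a universal constant $\ell_0$ with the following property. Let $f\in\mathcal A_\ell$ with $\ell>1$, or $f\in\mathcal S_{\alpha,\beta}$ with $\alpha,\beta\ge\ell_0$. Then there are diffeomorphisms $h$ of $[-1,1]$, arbitrarily $C^\infty$ close to the identity, such that $h\circ f$ is hyperbolic.*

**Monotonicity of bifurcations.** The following family appears among the open questions of [KvS]:
$$f_t(x)=\begin{cases}t-1-t|x|^\alpha,&x<0,\\ t-1-tx^\beta,&x\ge0,\end{cases}\qquad t\in[1,2].$$

**Theorem 2.** *If $\alpha,\beta\ge\ell_0$, then the kneading sequence and the topological entropy of $f_t$ are monotone in $t$. The parameters for which $f_t$ has a periodic attractor are dense.*

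**Transversality.** Let $z\neq0$, and let $n$ be the first time with $f^n(z)=0$. Let $Y_k$ be the height of $f^k(z)$. We call $z$ a *minimal precritical point* if $Y_0<Y_k$ for $0<k<n$. Put
$$w_k=\frac1{Df^k(f(z))},\qquad \Sigma_z(Y)=\sum_{0\le k<n,\ Y_k\le Y}w_k .$$
If $f\in\mathcal A_\ell$ and $f(0)\ne0$, we first make a $C^3$ change of coordinates so that $f(x)=f(0)-|x|^\ell$ near $0$.

**Theorem 3.** *Let $f$ be as in Theorem 1, and assume that the orbit of $0$ does not converge to a periodic orbit. Then there exist $H>0$ and $\gamma\in(0,1)$ such that every minimal precritical point satisfies*
$$\Sigma_z(Y)\ge\gamma\,(Y_0/Y)^{1-\gamma}\qquad\text{for }Y_0\le Y\le H .$$

In Sections 4–7 we treat $\mathcal A_\ell$. The changes needed for $\mathcal S_{\alpha,\beta}$ are made in Section 8.

## 4. Some background material

**Lemma 1.** *Let $\varphi$ be a diffeomorphism of intervals with $S\varphi\ge0$.*

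*(i) If $N_\varphi(t)\le 2/(\Pi-t)$ at some $t<\Pi$, then the same inequality holds at all points to the left of $t$.*

*(ii) For all $t,u$ we have $1-N_\varphi(t)(u-t)/2>0$ and*
$$|\varphi(u)-\varphi(t)|\ge\frac{|\varphi'(t)|\,|u-t|}{1-N_\varphi(t)(u-t)/2}.$$

*Proof.* The function $|\varphi'|^{-1/2}$ is concave. Its tangent at $t$ is $u\mapsto|\varphi'(t)|^{-1/2}(1-N_\varphi(t)(u-t)/2)$. The value of this tangent at $\Pi$ is non-increasing in $t<\Pi$, which gives (i). The tangent lies above the graph, and integration gives (ii). ∎

We use two known theorems.

- Maps in our classes have no wandering intervals. See [SV] for $\mathcal A_\ell$ and [OS] for $\mathcal S_{\alpha,\beta}$.
- If $f\in\mathcal A_\ell$ and $0$ is not in the basin of a periodic attractor, then $0$ has a neighbourhood $W$ such that $Sf^{k+1}(x)<0$ whenever $f^k(x)\in W$ and $Df^{k+1}(x)\neq0$. See [K1] and [SV, Theorem C].

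Until the proof of Theorem 3 is complete, we assume its hypothesis. Since there are no wandering intervals, both precritical and eventually periodic points accumulate at $0$.

Call $X>0$ a *nice level* if the orbit of $X$ never enters $(-X,X)$. By taking the point of smallest positive height in an orbit, we see that there are arbitrarily small nice levels, and minimal precritical points arbitrarily close to $0$.

By an *inverse branch* we mean a local diffeomorphism $g$ with $f^n(f(0)-g(t))=t$ for some $n$.

**Lemma 2.** *There are a coordinate near $0$, a nice level $X_0$ and $\kappa>0$ such that the following hold on $[-X_0,X_0]$. We have $f(x)=f(0)-q(|x|)$ with $q(x)=(\kappa^{-1}\tan\kappa x)^\ell$, every inverse branch satisfies $Sg\ge0$, and every periodic point is repelling.*

*Proof.* Take $W$ nice, and split the orbit defining $g$ just after its last visit to $W$ before the final time. The first part has negative Schwarzian derivative. Along the second part the pullbacks of $W$ are disjoint and lie outside $W$. So this part has bounded distortion, and the derivatives of its partial inverses have bounded sum. The chain rule gives $Sg\ge-C$.

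Precomposing with $\kappa^{-1}\tan\kappa x$ adds $2\kappa^2$ to the Schwarzian derivative. Hence $Sg\geq 0$ near $0$ when $\kappa$ is large. The first return map to a small nice interval then has negative Schwarzian derivative. By the minimum principle, a non-repelling periodic point in this interval would attract $0$ (Singer's argument, see [MS]). ∎

Put $\nu(x)=xq''(x)/q'(x)$. The functions $\nu$ and $xq'/q$ are increasing, with limits $\ell-1$ and $\ell$ at $0$. We take $X_0$ so small that $\nu\le\ell$ and $Sq\le-(\ell^2-1)/(4x^2)$.

## 5. Real bounds

### 5.1. Branches and windows

Let $X\le X_0$ be nice, and suppose that $x\in[0,X)$ first returns to $(-X,X)$ at time $n$. Then $f^{n-1}$ maps an interval around $f(x)$ diffeomorphically onto $[-X,X]$. The corresponding inverse branch $g$ is a *branch of level $X$*. We identify $g(t)$ with $g(-t)$.

The *domain* of the branch is the set of $x\ge0$ with $q(x)\in g((-X,X))$. Domains are disjoint subintervals of $[0,X)$, and their positive endpoints are nice. Where $g\ge0$ we put $b=q^{-1}\circ g$, so that $b(t)$ returns to $t$. Then
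$$N_g=N_b+\nu(b)\frac{b'}b,\qquad Sb\ge\frac{\ell^2-1}4\Big(\frac{b'}b\Big)^2.\tag1$$

Suppose that $X$ is the outer endpoint of the domain of a branch $B$. Take $B$ decreasing, so that $b=q^{-1}\circ B$ satisfies $b(-X)=X$. We have $B(0)>0$, since otherwise the return map would be monotone on $[0,X]$ and the orbit of $0$ would converge to a periodic orbit.

Put $e=b(0)$, and let $\theta\in(0,e)$ be the fixed point of $b$. Write $b^2=b\circ b$. Since periodic points are repelling,
$$b(-t)>t\ \text{ on }[0,X),\qquad b^2(t)>t\ \text{ on }[0,\theta).\tag2$$
We call $(\theta,X)$ a *window* and $B$ its branch. The level $\theta$ is nice, and no level inside the window is nice.

Every branch of level $\theta$ is a restriction of a map
$$g\circ(-b)^k:[-X,\theta]\to\mathbb R,\qquad k\ge0,\tag3$$
where $g$ is a branch of level $X$ and $(-b)^k$ denotes an iterate. The level $\theta$ is again the outer endpoint of a window $(\theta_1,\theta)$. Its branch is $B_1=B\circ b$, and $\theta_1=b^2(-\theta_1)$. We put $e_1=b^2(0)$.

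### 5.2. The descent

Fix a level $y<X_0$ which is not nice. We approach $y$ through a decreasing family of nice levels, called *stages*. Each stage is either *plain* or *doubled*. The first stage $X_0$ is plain. From a stage $X>y$ we proceed as follows.

- **(a)** If $y$ lies in a domain with outer endpoint $X$, go to the inner endpoint $\theta$ of the window. The new stage is doubled. Stop if $\theta<y$.
- **(b)** Otherwise, if $X$ is doubled, go to the inner endpoint of the domain of its window branch. The new stage is plain.
- **(c)** Otherwise go to the outer endpoint of the domain containing $y$. The new stage is plain.

After infinitely many steps we pass to the limit, which is a plain stage, and continue by transfinite induction. The descent ends by crossing the window which contains $y$.

Put
$$P(\tau)=\frac{1+\tau}{1-\tau},\qquad \tau\oplus j=\frac{\tau+j}{1+\tau j},\qquad\text{so that } P(\tau\oplus j)=P(\tau)P(j).$$
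An inverse branch is *$\Pi$-regular* if
$$-\frac2{\Pi+t}\le N_g(t)\le\frac2{\Pi-t}\tag4$$
wherever it is defined and $|t|<\Pi$. For a map defined on $[-X,X]$, Lemma 1 shows that (4) is automatic if $\Pi\le X$, and otherwise needs checking only at the endpoints. In particular, $P(\tau)X$-regularity means that $1+X|N_g|\le1/\tau$.

Fix $L\in(\ell,\ell+1]$, and work at levels where $\nu\le L-1$, and hence $xq'/q\le L$. Put $\hat X=X$ if $X$ is plain. If $X$ is doubled, let $\hat X$ be the inner endpoint of its window.

**Definition.** The stage $X$ has *margin $m$* if, with $\tau=(1+m)/L$, all its branches are $P(\tau)\hat X$-regular and its window branch, if there is one, is $P(\tau)X$-regular.

**Proposition.** *There is $\eta>0$ such that, for each $L\in(\ell,\ell+1]$, all sufficiently small stages of all descents have margin $\eta$.*

### 5.3. Sketch of the proof and first estimates

The proof has three parts. First we show that no step makes a non-negative margin negative, and that large steps improve it (§§5.4–5.5). Next we show that large steps occur in every bounded range of scales (§5.6). Finally we combine these two facts (§5.7).

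The *size* of an interval $[x,X]$, or of a step from $X$ to $x$, is $\log(q(X)/q(x))$. Fix $m_1>0$ with $1+m_1<\ell$. In Lemmas 3–5 the stages have margins in $[m_0,m_1]$, where $m_0>-1$. The constants depend on $m_0$ but not on $L$.

We write $\mathbf g$ for one half ($t>0$ or $t<0$) of $g$, regarded as a function of $u=\log q(|t|)$. Lemma 1(ii) gives $tN_g(t)\ge-2$, so $N_{\mathbf g}\ge-C$ for every inverse branch. For window branches, and for all branches at a plain stage,
$$|N_{\mathbf g}|\le C.\tag5$$

**Lemma 3.** *Let a stage have a window $(\theta,X)$ of size $d$, and put $\mu=|b'(\theta)|$. Then $\mu\le\min(Cd,\mu_0)$ for a constant $\mu_0<1$. If $d$ is small, the domain of $B$ has size at most $Cd$.*

*Proof.* Let $\mathbf B$ be the decreasing half of $B$ and $u_\theta=\log q(\theta)$. By (5),
$$\mu q(\theta)=|\mathbf B'(u_\theta)|\le C\big(\mathbf B(u_\theta-1)-\mathbf B(u_\theta)\big)\le C\big(q(X)-q(\theta)\big).$$
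Since $\mu<1$, this gives $\mu\le Cd$. For small $d$, another use of (5) gives $q(\theta)-B(X)\le Cd^2q(\theta)$.

Now rescale so that $\theta=1$, and suppose $\mu\ge1/2$. On the interval of size $1$ below $\theta$, (1) and (5) give $N_{b^2}'\ge S(b^2)\ge c\ell^2$. Moreover $(b^2)'(1)=\mu^2$ and
$$|N_{b^2}(1)|=(1-\mu)|N_b(1)|\le C\ell(1-\mu).$$
If $\mu$ were close to $1$, integration would give $b^2(t)<t$ at the lower end of this interval. This contradicts (2). ∎

**Lemma 4.** *There is a non-decreasing function $\Gamma\ge0$, positive on $(0,\infty)$, with the following property. Consider a step of size $d$ from a stage $X$ with margin $m$ to a stage $x$, and let $\hat d$ be the size of $[\hat x,\hat X]$. Then $x$ has margin*
$$\min\big\{\,m+\Gamma(\hat d),\ \ \min\{m,(1-Cd)_+\,m\}+\Gamma(d)\,\big\}.\tag6$$

To prove this, we find upper bounds on $\tau'=(1+m')/L$ which guarantee margin $m'$ at the new stage. We then check that each of them allows the value (6).

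### 5.4. Proof of Lemma 4 for steps (b) and (c)

Rescale so that $X=1$, and write $1/x=P(j)$. Every branch of level $x$ is a restriction of
$$g\circ(\pm b_1)\circ\dots\circ(\pm b_k),\qquad k\ge0.\tag7$$
Here $g$ is a branch of level $1$. Each $b_i$ maps $[-1,1]$ into $[x,1]$ and comes from a $P(\tau)$-regular branch.

Put $\Pi=P(\tau')x$. The map $g$ is $\Pi$-regular if $\Pi\le P(\tau)\hat X$. This accounts for the first term in (6).

It remains to see when composition with one such $b$ preserves $\Pi$-regularity. We may assume $\Pi>1$. By symmetry it suffices to prove
$$1+N_{g\circ b}(1)\le\frac{\Pi+1}{\Pi-1}$$
for every $\Pi$-regular $g$. Put $N=N_b(1)$, $\mu=|b'(1)|$, $v=b(1)$ and $n=N_{q\circ b}(1)$, so that $1+n\le1/\tau$.

**Case 1: $b$ is increasing.** Lemma 1(ii) gives $2\mu\le(v-x)(1+N)$, and (1) gives $N\le n$. Hence
$$1+N_{g\circ b}(1)\le1+N+\frac{2\mu}{\Pi-v}\le\frac1\tau\,\frac{\Pi-x}{\Pi-1}.$$
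This suffices if $\tau'\le\tau/(1-j+j\tau)$. The right side is at least $\tau+cj$.

**Case 2: $b$ is decreasing.** Now $2\mu\le(1-v)(1+N)$, so
$$1+N_{g\circ b}(1)\le1+N+\frac{2\mu}{\Pi+v}\le(1+N)\frac{\Pi+1}{\Pi+x}.$$
Lemma 1(ii) for $q\circ b$ gives $2q'(v)\mu\le(1+n)(q(1)-q(v))$. Since $\nu\le L-1$, we have $q(1)-q(v)\le vq'(v)(v^{-L}-1)/L$. So (1) yields
$$1+N\le\frac\Lambda\tau,\qquad\text{where }\Lambda=1+\frac{L-1}{2L}(x^{-L}-1).\tag8$$
As $(\Pi-1)/(\Pi+x)=(\tau'-j)/(1-j)$, it suffices that $\tau'\le j+\lambda\tau$, where $\lambda=(1-j)/\Lambda\in(0,1)$. Equivalently,
$$m'\le\lambda m+(\lambda-1+Lj).$$

We claim that $\lambda>1-Lj$. This is clear if $Lj\ge1$. Otherwise the inequality $\tanh Lu<L\tanh u$ gives $x^{-L}=P(j)^L<P(Lj)$, and so $\Lambda<(1-j)/(1-Lj)$.

Thus $\lambda-1+Lj$ is positive, and it extends continuously and positively to $(j,L)\in(0,1]\times[\ell,\ell+1]$. This proves (6). ∎

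### 5.5. Proof of Lemma 4 for step (a)

Rescale so that $\theta=1$, and put $N=N_b(1)$, $\mu=|b'(1)|$ and $n=N_B(1)$. Let $G_k=g\circ(-b)^k$ be as in (3). The map $G_0$ is $P(\tau)\hat X$-regular, which again accounts for the first term in (6).

**The lower bound in (4).** The map $-b$ fixes $-X$. Put $\mu_1=|b'(-X)|$ and $N_1=-N_b(-X)$. By (1) and Lemma 1(ii),
$$\frac{N_1}2\le\frac1{(P(\tau)-1)X},\qquad \mu_1\le(X-1)\Big(\frac1{X+1}+\frac{N_1}2\Big).$$
For $\Pi\le X$ the lower bound is automatic. For $\Pi>X$ it passes from $G_k$ to $G_{k+1}$ if $N_1(\Pi-X)/2+\mu_1\le1$. By the two inequalities above, this holds when
$$\Pi-1\le(P(\tau)-1)\frac{2X}{X+1}.\tag9$$
Condition (9) allows a margin $m+\Gamma(d)$. It also gives the lower bound for $B_1$, since $B$ is $P(\tau)X$-regular.

**The upper bound for $B_1$.** By (1), $N_{B_1}(1)=(1-\mu)n+\mu\nu(1)$. Writing $X=P(j_X)$, we get
$$L-1-N_{B_1}(1)\ge(1-\mu)\Big(L-\frac1{\tau\oplus j_X}\Big).$$
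By Lemma 3, $1-\mu\ge\max(1-Cd,1-\mu_0)$. So this bound allows (6).

**The upper bound for the other branches.** If $N_{G_k}(1)\le2/(\Pi-1)$, then $N_{G_k}(-1)\le2/(\Pi+1)$ by Lemma 1(i). Hence the upper bound passes to $G_{k+1}$ if
$$N+\frac{2\mu}{\Pi+1}\le\frac2{\Pi-1}.$$
If $N\le0$ this always holds, and we put $R=1$. Otherwise it holds exactly when $\Pi\le P(1/R)$, where $R>1$ and $j$ are defined by
$$\mu=Rj,\qquad N=(R-1)(1-j).$$

We now compare $b$ with the Möbius map
$$M(t)=1-\frac{\mu(t-1)}{1-N(t-1)/2}.$$
By Lemma 1(ii), $b\ge M$ to the left of $1$ and $b\le M$ to the right of $1$. A direct calculation gives
$$M(-P(j))=P(j),\qquad P(M(t))=-\frac{P(t)+R+j}{\mu}.$$

The function $M(-t)$ is concave for $t\geq 1$, with $M(-1)>1$ and $M(-X)\le X$. The first identity therefore gives $X=P(j\oplus j')$ with $j'\ge0$. Put $\tau^*=\tau\oplus j'$. Then $1+n\le1/(\tau^*\oplus j)$ and $N\le n+(L-1)Rj$. Combining these,
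$$\frac1R\ge\frac{(1-Lj)(\tau^*+j)}{1-j^2}.\tag{10}$$

The second identity gives, for those $t\in[-1,1)$ at which $b^2$ is defined,
$$P(b^2(t))\le\frac{P(t)+(R+j)(1-\mu)}{\mu^2}.\tag{11}$$
Taking $t=-\theta_1$, we see that $\xi=P(\theta_1)$ satisfies $\mu^2\xi-1/\xi\le(R+j)(1-\mu)$. The left side increases with $\xi$, and the inequality fails at $\xi=1/(Rj^2)$. Hence
$$P(\theta_1)\le\frac1{Rj^2},\qquad\text{that is,}\qquad\frac1{\theta_1}\ge P(Rj^2).\tag{12}$$

At the new stage we need $\Pi=P(\tau')\theta_1$. So it suffices that
$$\tau'\le\tau_1:=\frac1R\oplus Rj^2=\frac{1/R+Rj^2}{1+j^2}.$$
If $Lj\ge1$, then $d\ge c$ and $\tau_1\ge2j/(1+j^2)\ge2L/(L^2+1)>1/L$, which allows (6). If $Lj<1$, we use $R\ge2L-L^2/R$ and then (10), and obtain
$$L\tau_1-1\ge\frac{(1-Lj)(1-L^2j^2)}{1-j^4}\,(L\tau^*-1)+\frac{(L^2-1)^2j^4}{1-j^4}.$$
The first coefficient lies in $[(1-Cj)_+,1]$, and $L\tau^*-1\ge m+cj'$. When $d$ is bounded below, so is one of $j$ and $j'$. This gives (6). ∎

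### 5.6. Large steps occur at every scale

**Lemma 5.** *There is $\delta>0$ such that, if two stages bound an interval of size more than $8$, then some step between them has size at least $\delta$.*

*Proof.* Suppose that all these steps are smaller than $\delta$, and follow the descent from the upper stage. As long as $[y,X]$ has size at least $1$, Lemma 3 excludes steps of type (a). So after at most one step we have plain stages $X_1>X_2>\cdots$ joined by steps of type (c).

Put $u_i=\log q(X_i)$ and $d_i=u_i-u_{i+1}$. Let $g_i$ be the branch of level $X_i$ whose domain contains $y$. Take it increasing, so that $g_i(X_i)=q(X_{i+1})$. A *run* is a maximal block of indices in which each $g_i$ is a restriction of the previous one.

A run has total size less than $4$. Otherwise one branch would agree with $q$, up to a factor $1+O(\delta)$, at four levels spaced by sizes $1+O(\delta)$. This is impossible for small $\delta$, because the branch does not expand cross-ratios, whereas $q$ expands this one by a definite factor.

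Suppose that a run ends at $i$. By (7), one half of $g_i$ maps $[u_{i+1},u_i]$ over $[q(y),q(X_{i+2})]$. By (5), this half has derivative at least $ce^{u_i}/\delta$ in absolute value on $[u_i-1,u_i]$. Since $g_i\le e^{u_i}$, it must be the increasing half. As the run has bounded size, (5) gives $\mathbf g_k'(u_k)\ge ce^{u_k}/\delta$ throughout the run.

For $k\ge2$, (7) shows that $g_k$ extends to level $X_{k-1}$ with values at most $e^{u_k}$. Since $N_{\mathbf g_k}\ge-C$,
$$e^{u_k}-e^{u_{k+1}}\ge\mathbf g_k(u_{k-1})-\mathbf g_k(u_k)\ge c\,e^{u_k}d_{k-1}/\delta .$$
Thus $d_k\ge2d_{k-1}$ in every run which ends. There are therefore finitely many such runs, and their total size is at most $2\delta$.

It follows that the last run is infinite, and that it converges to a level $p$ within size $5$ of the upper stage. This level is the outer endpoint of a domain containing $y$. So the next step has type (a), a contradiction. ∎

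### 5.7. Proof of the Proposition

At a limit stage, each return to the open interval is also a first return at all sufficiently late preceding stages. Hence margins pass to the limit.

The branches of level $X_0$ have bounded nonlinearity, by the disjointness argument in Lemma 2. Lemma 4 with $L=\ell+1$ then gives a positive lower bound for $\tau$ at all stages. This provides a value of $m_0$ valid for every $L$.

Now fix $L$, and call a step *large* if $d\ge\delta$. For a large step from $X$, either $\hat d\ge\delta/2$, or $X$ is doubled and $[\hat X,X]$ has size at least $\delta/2$. In the second case the preceding step has $\hat d\ge\delta/2$, and its size is bounded below by Lemma 3. So there is $\gamma_1>0$ such that a large step, together with its predecessor if necessary, takes margin $m$ to margin $\min(m,0)+\gamma_1$.

No step lowers $\min(m,0)$. Also, a sufficiently large step of type (b) or (c) gives margin $m_1$ at once, because the maps (7) extend to the old level.

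A step of type (a) cannot jump over a nice level, and nice levels accumulate at $0$. Hence, by Lemma 5, before reaching a sufficiently small stage the descent does one of two things. Either it makes as many large steps as we wish in the region where $\nu\le L-1$, or it makes a very large step of type (b) or (c) ending there. In both cases margin $0$ is reached, and it persists.

We now repeat the argument with $m_0=0$, and with $\delta$ so small that $C\delta\le1/2$. Every large step then ends with margin $\gamma_1$. By Lemma 5, the following small steps have total size at most $8$. So by (6) the margin stays above $\eta=\gamma_1e^{-16C}$. ∎

Note that $\eta$ depends only on the constants of Lemmas 3–5 for $m_0=0$.

## 6. A vector field with monotone coboundary

Fix $1<r<\ell<L$ with $L-r$ small in terms of $\eta$ and $\mu_0$. In particular $(1+\eta)/L\ge1/r$. Put
$$\sigma_g(t)=r-1-tN_g(t).$$
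If $\sigma_g\ge0$, then the corresponding return map is convex as a function of height. By the Proposition this holds at small plain stages. At doubled stages it may fail, and the next lemma controls the defect.

**Lemma 6.** *Let the descent cross a sufficiently small window $(\theta,X)$. There are a function $s\ge0$ on $[0,\theta]$, a continuous non-decreasing function $D:[0,\theta]\to[0,\mu_0^2\ell]$, and a number $\Delta\in[0,1-1/L]$ with the following properties.*

*(i) $D$ vanishes at $0$ and outside the domain of $B_1$.*

*(ii) $\sigma_B(t),\sigma_{B_1}(t)\ge s(|t|)$ for $|t|\le\theta$, and $D(b^2(t))\le D(t)+s(t)$ for $0\le t\le\theta$.*

*(iii) Every branch $g$ of level $\theta$ has $\sigma_g(\pm\theta)\ge-D(\theta)$. If an inverse branch on $[0,\theta]$ or $[-\theta,0]$ satisfies this inequality at the outer endpoint, then $\sigma_g(t)\ge-D(|t|)$ throughout, and $\sigma_g(t)\ge-\ell\Delta$ for $|t|\le e_1$.*

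*(iv) $\sigma_{B_1}(t)\ge L\Delta$ for $|t|\le\theta_1$.*

*Proof.* Use the notation of §5.5, with $\theta=1$, and put
$$s(t)=\frac{r^2-1}{P(t)+r},\qquad\Delta=\frac{s(\theta_1)}L .$$
If $1+N_g(1)\le Q$ and $Q\ge r$, then Lemma 1(i) gives, for $0\le t\le1$,
$$-\sigma_g(t)\le Q-r-\frac{Q^2-1}{P(t)+Q}\le Q-r-\frac{Q-1}{r-1}\,s(t).\tag{13}$$
Taking $Q=r$ proves (iv) and the first part of (ii).

By §5.5, every branch of level $\theta$ has $\sigma_g(\pm1)\ge-(R-r)_+$. So if $R\le r$, or if $B_1$ is the only branch, we can take $D=0$.

Assume from now on that neither is the case. Then $rj<\mu\le\mu_0$. Since $\tau^*\ge(1+\eta)/L$ and $L-r$ is small, (10) implies $R\le r(1-j^2)/(1-r^2j^2)$. This has the following consequences:
$$R-r\le\frac{r(r^2-1)j^2}{1-r^2j^2},\qquad R-r\le rj^2(Rr-1),\qquad R+j\le r(1+\mu).\tag{14}$$
The last inequality and (11) give
$$s(b^2(t))\ge\mu^2s(t)\qquad(-1\le t\le1).\tag{15}$$

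Put $s_0=\mu^2s(-1)=\mu^2(r^2-1)/r$ and $K=(R-r)/s_0$, and define
$$D=K(s_0-s)_+ .$$
The first two inequalities in (14) give
$$K\le\frac1{1-\mu^2},\qquad K\le\frac{Rr-1}{r^2-1}\le\frac{R-1}{r-1},\qquad D\le R-r\le\mu_0^2r .$$
The inner endpoint of the domain of $B_1$ is $b^2(-1)$, so (15) proves (i). By (15) and the first bound for $K$,
$$D(b^2(t))-D(t)\le K(1-\mu^2)s(t)\le s(t),$$
which proves (ii). The second bound for $K$, together with (13) for $Q=R$, gives $\sigma_g\ge-D$.

Finally, if $0\le t\le e_1$, then $s(t)\ge\mu^2(r-1)$ by (15). So (13) and (14) give
$$-\sigma_g(t)\le R-r-(R-1)\mu^2\le r(r-1)j^2 .$$
By (12), $s(\theta_1)\ge(r^2-1)rj^2/2$. Thus $-\sigma_g(t)\le2s(\theta_1)/(r+1)\le\ell\Delta$. ∎

Let $y$ be a small level which is not nice. Let $F$ be the first return map to $[-y,y]$, regarded as a map of heights in $[0,q(y)]$. For a function $V$ put $F^*V=(V\circ F)/F'$, with value $0$ where $F=0$.

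**Lemma 7.** *There is $c>0$ such that, for every sufficiently small level $y$ which is not nice, there is a Lipschitz function $V$ on $[0,q(y)]$ with $V(0)=0$ and $c\le V'\le1$ for which $Z=V-F^*V$ satisfies*
$$0<Z(q(y))\le q(y)/c,\qquad Z(Y')-Z(Y)\ge c\,(Y'-Y)$$
*for all $Y<Y'$ in the domain of $F$.*

*Proof.* Let $(\theta,X)$ be the window containing $y$, with $B,b,e$ as in §5.1. A return from $x\le y$ to $t\in[-y,y]$ is described by $G(t)=q(x)$, where $G=g\circ(-b)^k$ and $g$ is a branch of level $X$. Write
$$U(x)=V'(q(x)),\qquad\omega(x)=\frac{V(q(x))}{xq'(x)}.$$
Differentiating $F(G(t))=q(|t|)$ twice, we find
$$Z'(q(x))=U(x)-U(|t|)+\omega(|t|)\big(\nu(|t|)-tN_G(t)\big).$$
Since $\nu\ge\ell-1>r-1$, we obtain $Z'\ge c$ once $U$ is bounded below by a positive constant and
$$U(x)-U(|t|)+\omega(|t|)\,\sigma_G(t)\ge0.\tag{16}$$

**Step 1: the basic field.** Given $D$ as in Lemma 6, let $V_D$ solve the linear equation
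$$V(0)=0,\qquad U(x)=1-\int_0^x\omega\,dD .$$
As long as $V_D$ is positive it is concave, so $\omega$ is non-increasing and at most $1/\ell$. Hence $1-\mu_0^2\le U\le1$ throughout. By the monotonicity of $\omega$, the field $V_D$ satisfies (16) in each of two situations:

- **(I)** $D(x)=0$ and $\sigma_G(t)\ge-D(|t|)$;
- **(II)** $\sigma_G(t)\ge0$ and $D(x)\le D(|t|)+\sigma_G(t)$.

**Step 2: information from the preceding window.** If $X$ is doubled, let $D^*,s^*,\Delta^*$ be given by Lemma 6 for the preceding window. Our $B,e,\theta$ are then the $B_1,e_1,\theta_1$ of that window. If $X$ is plain, let $D^*,s^*,\Delta^*$ be zero.

For $t<0$, (1) gives
$$\sigma_{G\circ(-b)}(t)\ge\sigma_B(t)+\frac{tb'(t)}{b(t)}\,\sigma_G(-b(t)).$$
The coefficient is positive, and it is less than $1$ at $t=-X$. By induction on $k$, we get $\sigma_G(-X)\ge-D^*(X)$. So whenever $k=0$ or $t<0$,
$$\sigma_G(t)\ge-D^*(|t|),\qquad\text{and}\qquad\sigma_G(t)\ge-\ell\Delta^*\ \text{ if }|t|\le e.\tag{17}$$
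If moreover $g=B$, the same induction gives $\sigma_G(t)\ge s^*(|t|)$.

**Step 3: the case $y\ge e$.** Take $V=V_{D^*}$. Every return has $k=0$ or $t<0$. If $g\ne B$, then (I) holds by (17). If $g=B$, then $x\le b(-|t|)$: this is clear for $k=0$, and for $k\geq1$ we have $x<\theta$. So (II) holds by Lemma 6(ii).

**Step 4: the case $y<e$.** Let $D,s$ be given by Lemma 6 for the window $(\theta,X)$ itself. Take $V=V_D$ on $[0,q(\theta)]$, and extend it by
$$U(x)=\min\{U(b(x)),\,1-\Delta^*\}\qquad(\theta<x\le y).$$
We check (16) for three kinds of returns.

*If $x<\theta$ and $|t|<\theta$*, then $G$ is a branch of level $\theta$. By Lemma 6, (II) holds if $G=B_1$, and (I) holds otherwise.

*If $x>\theta$*, then $G=B$ and $x=b(t)$ with $0<t<\theta$. By Lemma 6(ii),
$$U(b(x))=U(b^2(t))\ge U(t)-\omega(t)\sigma_B(t).$$
Since $\omega(t)\ge U(t)/L$ and $\sigma_B(t)\ge L\Delta^*$, we also have $1-\Delta^*\ge U(t)-\omega(t)\sigma_B(t)$.

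*If $x<\theta<|t|$*, there are two possibilities. If $x$ is in the domain of $B_1$, then $G=B$ and $x=b(t)$ with $t>\theta$. So $U(x)\ge U(t)$ and $\sigma_G(t)\ge0$. Otherwise $U(x)=1$ and $U(|t|)\le1-\Delta^*$. Since $k=0$ or $t<0$, (17) gives $\omega(|t|)\sigma_G(t)\ge-\Delta^*$.

**Step 5: the value at the endpoint.** If $y\ge e$, then $Z$ is continuous and increasing on $[q(e),q(y)]$. Hence $0<V(q(e))\le Z(q(y))\le V(q(y))\le q(y)$.

If $y<e$, then $F'<0$ at $q(y)$. Hence $0<Z(q(y))\le q(y)+|\mathbf B'(u)|$, where $\mathbf B(u)=q(y)$. By (5), $|\mathbf B'(u)|$ is at most $C\mu q(\theta)$ if $u\ge u_\theta-1$, and at most $C(\mathbf B(u)-\mathbf B(u+1))$ otherwise. Both quantities are at most $Cq(y)$.

**Step 6: the jumps.** Let $A$ be the first return map to $(-X,X)$, written in heights. Extend $V$ to $(q(y),q(X))$ by requiring $V=A^*V$ there. This is possible by (2).

The extension jumps by $-Z(q(y))<0$ at $q(y)$. Its other jumps are pullbacks of this one, and they accumulate only at $q(X)$. The pullback of a downward jump of a vector field is a downward jump, whatever the orientation. Also $V(Y)\to0$ as $Y\to q(X)$, because $q(X)$ is a repelling fixed point.

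On each domain of level $X$ we have $Z=V-A^*V$. This function is continuous where $F=0$, and it has only upward jumps. So $Z(Y)-cY$ is non-decreasing on each domain. At the positive endpoints of the domain $Z-V$ tends to $0$. Since $V(Y)-cY$ is non-decreasing, the required inequality also holds between different domains. ∎

## 7. Transversality and density of hyperbolicity

**Proof of Theorem 3.** Take $H$ so small that Lemma 7 applies up to height $H$. Let $Y_0=H_0<H_1<\cdots$ be the heights $Y_k\le H$, $k<n$, in increasing order. Put $\Sigma_i=\Sigma_z(H_i)$.

The level with height $H_i$ is not nice, since its orbit reaches $0$. Let $V$ and $Z$ be given by Lemma 7 for this level. By the chain rule the following sum telescopes:
$$\sum_{k<n,\ Y_k\le H_i}w_kZ(Y_k)=V(Y_0).$$
Summation by parts turns this into
$$Z(H_i)\,\Sigma_i=V(Y_0)+\sum_{a<i}\Sigma_a\big(Z(H_{a+1})-Z(H_a)\big).\tag{18}$$
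By induction all $\Sigma_i$ are positive. Put $I(Y)=Y_0+\int_{Y_0}^Y\Sigma_z$ and $\gamma=c^2$, where we may take $c<1$. Then (18) and Lemma 7 give $\Sigma_i\ge\gamma I(H_i)/H_i$. Therefore
$$I(H_{i+1})\ge I(H_i)\Big(1+\gamma\Big(\frac{H_{i+1}}{H_i}-1\Big)\Big)\ge I(H_i)\Big(\frac{H_{i+1}}{H_i}\Big)^\gamma .$$
So $I(H_i)\ge Y_0^{1-\gamma}H_i^\gamma$, and $\Sigma_i\ge\gamma(Y_0/H_i)^{1-\gamma}$. ∎

**Proof of Theorem 1.** Suppose that $\mathcal O$ is a small convex $C^\infty$ open neighbourhood of the identity such that $h\circ f$ is not hyperbolic for any $h\in\mathcal O$.

By the usual Kupka–Smale argument, for a residual set of $h\in\mathcal O$ all periodic orbits of $h\circ f$ are hyperbolic and $0$ does not land on a repelling one. For these $h$ the hypothesis of Theorem 3 holds.

For no $h\in\mathcal O$ is $0$ periodic, since otherwise nearby maps from the residual set would be hyperbolic. It follows that all precritical points are simple solutions of their equations and never collide. So each of them has a continuation $z(h)$ over $\mathcal O$, and their order is constant. In particular, minimality does not depend on $h$. Put
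$$\zeta_z(h)=f(0)-f(z(h))>0 .$$

For rational $a\in(-1,1)$, define a vector field by $\chi_a(x)=(1-x)e^{-1/(x-a)}$ for $x>a$ and $\chi_a(x)=0$ for $x\le a$. Let $\Phi_a^t$ be its flow, and let $\partial_a$ denote differentiation along $t\mapsto\Phi^t_a\circ h$.

Fix $h$ in the residual set, and take $a$ slightly below the critical value of $h\circ f$. The logarithmic derivative of $\chi_a$ is then very large between $a$ and the critical value. So, in the coordinates of Theorem 3, $\chi_a$ is a non-increasing function $\chi(Y)$ of the height, with $\chi(0)>0$ and $\chi=0$ beyond $H$.

Differentiating the equation which defines $z$, we find that $\partial_a\zeta_z$ equals, up to a factor bounded away from $0$ and $\infty$,
$$\sum_{k<n}w_k\chi(Y_k)=\int_{Y_0}^H\Sigma_z\,|\chi'|\,dY\ \ge\ \gamma\,(Y_0/H)^{1-\gamma}\chi(Y_0).$$
Moreover $Y_0$ is comparable to $\zeta_z$. Hence $h$ belongs to one of the countably many closed sets
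$$E_{a,N}=\big\{h\in\mathcal O:\ \partial_a\zeta_z\ge N^{-1}\zeta_z^{1-1/N}\text{ for all minimal }z\text{ with }\zeta_z<1/N\big\}.$$

By Baire's theorem, some $E_{a,N}$ has interior. It then contains an arc $\Phi_a^t\circ h$, $-t_0\le t\le0$, with $h$ in the residual set. Let $z$ be minimal with $\zeta_z(h)<1/N$. Along the arc we have $\partial_a(\zeta_z^{1/N})\ge N^{-2}$, while $\zeta_z$ stays positive. So $\zeta_z(h)\ge(t_0/N^2)^N$. This is impossible, since minimal precritical points accumulate at $0$. ∎

## 8. Asymmetric critical points

Let $f\in\mathcal S_{\alpha,\beta}$ and put $\ell=\min(\alpha,\beta)-1$. Near $0$ we use the coordinate $x=\pm(\text{height})^{1/\ell}$, so that $q(x)=x^\ell$ and $\nu=\ell-1$.

On each side, the original coordinate is a $C^3$ diffeomorphic image of a power of $|x|$ with exponent less than $1$. It therefore has positive Schwarzian derivative near $0$. So inverse branches are homeomorphisms with $Sg\ge0$ *on each side of $0$ separately*. We still have $tN_g(t)\ge-2$, and $tg'(t)\to0$ as $t\to0$.

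Lemma 1 was applied across $0$ only in the proofs of Lemmas 4 and 6, so these are the two proofs we must replace. We redefine
$$P(\tau)=\frac1{1-\tau},\qquad\tau\oplus j=\tau+j-\tau j,\qquad L=\frac{\ell+3}2,\qquad m_1=\frac14 .$$
In (4) we require the upper bound only for $t>0$ and the lower bound only for $t<0$. Thus $P(\tau)X$-regularity means that $1+tN_g(t)/2\le1/\tau$ at $t=\pm X$. At a doubled stage we take $\hat X$ to be the point $e$ of its window.

Since $N_{\mathbf g}=(1+tN_g)/\ell$, the constants in (5) and in Lemmas 3 and 5 are independent of large $\ell$. We now prove Lemma 4 with the same uniformity.

### 8.1. Steps (b) and (c)

Use the notation of §5.4, so that $j=1-x$. We need $1+N_{g\circ b}(1)/2\le\Pi/(\Pi-1)$. We apply Lemma 1(ii) on $(0,1]$.

If $b$ is increasing, then $\mu\le j(1+N/2)$ and $1+N/2\le1/\tau-(\ell-1)\mu/2$. So $\mu\le j/\tau_2$, where $\tau_2=\tau(1+(\ell-1)j/2)$. Evaluating the affine function of $\mu$ below at $0$ and at $j/\tau_2$, we get
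$$1+\frac{N_{g\circ b}(1)}2\le\frac1\tau-\frac{\ell-1}2\mu+\frac\mu{\Pi-1}\le\max\Big\{\frac1\tau,\ \frac1{\tau_2}\frac{\Pi-x}{\Pi-1}\Big\}.$$
So it suffices that
$$\tau'\le\min\{\tau\oplus j,\ \tau_2\}.\tag{19}$$

If $b$ is decreasing, then $\mu\le(1-v)(1+N/2)$ and $N_g(v)\ge-2/v$. As in (8),
$$1+\frac{N_{g\circ b}(1)}2\le\frac{1+N/2}{x}\le\frac\Lambda{\tau x},\qquad\Lambda=1+\frac{\ell-1}{2\ell}(x^{-\ell}-1).$$
So it suffices that $m'\le\lambda m+(\lambda-1+Lj)$, where now $\lambda=x^2/\Lambda$.

The estimate for $\Lambda$ in §5.4, with exponent $\ell$, gives $\lambda\ge x(1-(\ell+1)j/2)\ge1-Lj$. As $\ell\to\infty$, the gain $\lambda-1+Lj$ converges locally uniformly in $d$ to $d/2-\tanh(d/2)>0$. For $d\ge5$ and large $\ell$ it is at least $Lj-1\ge1$. This gives (6) uniformly.

### 8.2. Step (a)

On the negative side, apply the increasing case of §8.1 to the map $t\mapsto b(-t)$, which sends $[0,X]$ to $[e,X]$. It shows that (9) may be replaced by $\Pi\le P(\tau_3)e$, where $\tau_3$ is the right side of (19) with $j=1-e/X$. One of $[\theta,e]$ and $[e,X]$ has size at least $d/2$, so this allows a margin $m+\Gamma(d)$.

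The upper bound for $B_1$ follows as before, from
$$1+N_{B_1}(1)/2\le\frac{1-\mu}{\tau\oplus j_X}+\mu L .$$

For the other branches with $k\ge1$, the bound $tN_G\ge-2$ gives
$$1+N_{G_k}(1)/2\le R:=1+N/2+\mu .$$
We may assume $R>1$. Put $j=\mu/R$. Comparison with the Möbius map $M$ gives $e\ge M(0)=P(j)$ and $e_1\le M(M(0))$. The second inequality reads
$$1-e_1\ge\frac{\mu^2}{R(1-\mu)+\mu^2}\ge Rj^2.\tag{20}$$

Write $X=P(j\oplus j')$, $\tau^*=\tau\oplus j'$ and $J=(L-1)j$. By (1), $R=1+n/2+RJ$. Hence
$$\frac1R\ge(1-J)(\tau^*\oplus j)=\frac{(1-J)\big(1+J+(1-j)(L\tau^*-1)\big)}L.\tag{21}$$
By (20), it suffices that $\tau'\le\tau_1:=1/R+(R-1)j^2$.

If $J\ge1$, then $d\geq c$ and $\tau_1\ge2j-j^2\ge3/(2L)$. If $J<1$, we use $R\ge2(L-1)-(L-1)^2/R$ and (21), and obtain
$$L\tau_1-1\ge(1-J^2)(1-J)(1-j)(L\tau^*-1)+J^4 .$$
This proves Lemma 4. Consequently the Proposition holds with constants $\eta$ and $\mu_0$ independent of $f$ and of large $\ell$.

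### 8.3. The defect

Take $r=\ell-1$ and put $\rho=\ell/2$, so that $\sigma_g=2(\rho-1)-tN_g$. For large $\ell$ we have $(1+\eta)/L\ge1/\rho$. Put
$$s(t)=\frac{2\rho(\rho-1)}{P(t)+\rho-1},\qquad\Delta=0 .$$
If $1+N_g(1)/2\le Q$ with $Q\ge\rho$, then Lemma 1(i) gives $-\sigma_g\le2(Q-\rho)-s$ on $(0,1]$. So we take
$$D=(2(R-\rho)-s)_+ .$$
All assertions of Lemma 6 follow once we know that $D\le\mu_0^2\ell$ and that $D=0$ on $[0,e_1]$.

We may assume $R>\rho$, so that $\rho j<\mu_0$. Since $L\tau^*-1\ge\eta$ and $L/\rho\to1$, inequality (21) gives, for all $\ell$ beyond a universal constant,
$$\frac1R\ge\frac{1-(\rho-1)^2j^2}\rho .$$
Hence $R-\rho\le(\rho-1)\mu^2$. This gives $D\le\mu_0^2\ell$ and $R\le\rho(1+\mu)$. By (20),
$$s(e_1)\ge\frac{2\rho(\rho-1)\mu^2}{R(1-\mu)+\rho\mu^2}\ge2(\rho-1)\mu^2\ge2(R-\rho).$$
So $D=0$ on $[0,e_1]$, and Lemma 6 is proved.

Lemma 7 and Section 7 now apply as written. The bound $\omega\ge U/L$ in Step 4 is not needed, because $\Delta^*=0$. This completes the proofs of Theorems 1 and 3.

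### 8.4. Proof of Theorem 2

For $f_t$ the coordinate above is global, and all inverse branches satisfy $Sg\ge0$ on each side. We start the descent from the whole interval, whose height is $t$. Its only branch has $xN_g(x)<0$ for $x\neq0$, so this stage has margin $m_1$. By the last part of §5.7, all stages have margin $\eta$. Thus Lemma 7 holds at all levels which are not nice, with $c$ independent of $t$, whenever $f_t$ has no periodic attractor.

Suppose instead that $0$ has period $n\geq 2$, and let $y$ be the level of a non-zero point of its orbit. The same proof applies to $y$. Indeed, all other periodic orbits are repelling. A window branch whose domain contains $y$ has $B(0)>0$, and (2) holds for positive arguments. The only new possibility is $e_1=0$. In that case $y=e$, and Step 3 of Lemma 7 applies without crossing the last window.

Now use (18) with $z=0$, $Y_0=0$ and $\Sigma_0=1$. It shows that $\Sigma_z>0$ on $[0,t]$. Since $\partial_tf_t=(1+f_t)/t$,
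$$\frac{\partial_tf_t^n(0)}{Df_t^{n-1}(f_t(0))}=\sum_{k<n}w_k\Big(1-\frac{Y_k}t\Big)=\frac1t\int_0^t\Sigma_z\,dY>0 .$$
Positivity of this quotient at every parameter with a periodic critical point implies that the kneading sequence and the entropy are monotone; see [Ts, LSS].

Finally, suppose that no parameter in some interval has a periodic attractor. The minimal precritical points persist on this interval, and they accumulate at $0$. By the same calculation and the proof of Theorem 3, their heights satisfy
$$\frac{dY_0}{dt}=\frac{I(t)}t\ge cY_0^{1-\gamma}.$$
As in Section 7, this bounds these heights away from zero at an interior parameter, a contradiction. ∎
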